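\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Fol{\operatorname{F{\o}l}}
\def\BB{\mathcal B}
\def\AA{\mathcal A}

\title{On the tameness at infinity of amenable groups with polynomial fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely presented amenable group with polynomial Dehn function is
simply connected at infinity, unless it is virtually $\Z^2$ or its F{\o}lner function
grows like a tower of exponentials of logarithmic height. The last case does not occur
for solvable groups. In higher degrees the same method shows that polynomial fillings
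force $H^n(G,\Z G)$ to vanish, unless $G$ is virtually nilpotent or has such a
F{\o}lner function. It follows that solvable, and more generally elementary amenable,
automatic groups are virtually abelian. In the second part we prove that a finitely
presented metabelian group is simply connected at infinity unless it is commensurable
with a Baumslag--Solitar group $B(1,m)$. In particular, all finitely presented
metabelian groups are qsf.

\vspace{0.1cm}\noindent{\bf Keywords:} Simple connectivity at infinity, quasi-simple
filtration, automatic group, amenable group, metabelian group.

\vspace{0.1cm}\noindent{\bf MSC Subject:} 20 F 65, 20 F 16, 20 F 69, 57 M 07.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A finitely presented group $G$ is {\em simply connected at infinity} (abbreviated
{\em sci}) if every compact subset of its Cayley complex lies in a larger one, outside
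of which all loops can be contracted without meeting the first. This is the strongest
of the usual tameness conditions at infinity. It implies the quasi-simple filtration
property ({\em qsf}) of Brick and Mihalik \cite{BM} and the vanishing of $H^2(G,\Z G)$.
We refer to \cite{Man} for a survey.

\vspace{0.2cm}\noindent
Funar and Otera \cite{FO} established the qsf property for many groups, among them
Grigorchuk's finitely presented amenable group. They left open whether every finitely
presented solvable group is qsf. The difficulty is torsion. Mihalik \cite{Mi} proved
that if the last non-trivial derived subgroup contains an element of infinite order,
then the group is sci or is, up to finite groups, a Baumslag--Solitar group
$B(1,m)=\langle a,t\mid tat^{-1}=a^m\rangle$. This does not apply, for instance, to the
finitely presented metabelian groups containing the lamplighter group in their
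torsion-by-abelian form.

\vspace{0.2cm}\noindent
We use no normal subgroups here, but a general position argument. We displace the
vertices of the Cayley complex independently at random within a F{\o}lner set. Each
cell is then replaced by a large simplex. The volume of this simplex is polynomial in
its diameter, while its position is spread over a much larger set, so it is unlikely to
meet a given compact set. The Lov\'asz local lemma allows us to arrange this for all
cells at once.

\vspace{0.2cm}\noindent
The argument needs one mild restriction. We say that the F{\o}lner function $\Fol$ of
an amenable group is of {\em tower type} if, for some $c>0$ and all large $r$, the
number $\Fol(r)$ is at least a tower of exponentials of height $c\log r$. This never
happens when $\Fol$ is bounded by a fixed iterate of the exponential, and in particular
it never happens for virtually solvable groups. Our first result is the following.

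\begin{theorem}\label{main1}
Let $G$ be a finitely presented amenable group with polynomially bounded Dehn function,
whose F{\o}lner function is not of tower type. Then $G$ is sci, unless it is virtually
$\Z^2$.
\end{theorem}

\noindent
The group $B(1,2)$ shows that exponential Dehn functions cannot be allowed, and the
product of two non-abelian free groups shows that amenability is needed. The method
works in every degree:

\begin{theorem}\label{main2}
Let $G$ be a finitely generated amenable group which is not virtually nilpotent and
whose F{\o}lner function is not of tower type. Assume either that $G$ has a combing of
polynomial length, or that $G$ is of type $F_n$ with polynomially bounded homological
filling functions up to dimension $n$. Then $H^n(G,\Z G)=0$.
\end{theorem}

\noindent
An old question in the theory of automatic groups asks whether a solvable automatic
group must be virtually abelian (see \cite{GH,Re}). This was known for nilpotent groups
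\cite{ECH}, for polycyclic groups \cite{Har} and for biautomatic groups \cite{GS,Ro}.
Groves and Hermiller \cite{GH} reduced the question to a class of nilpotent-by-abelian
groups and settled the nilpotent-by-cyclic ones. We know of no earlier proof of the
general case, which follows from Theorem \ref{main2}:

\begin{corollary}\label{auto}
Every solvable, and more generally every elementary amenable, automatic group is
virtually abelian. The same holds for every amenable automatic group of finite virtual
cohomological dimension whose F{\o}lner function is not of tower type.
\end{corollary}

\noindent
For solvable groups the proof of Theorem \ref{main1} tolerates Dehn functions as large
as $\exp((\log \ell)^k)$. In section 6 we show that such a bound always holds for
finitely presented metabelian groups with torsion derived subgroup. This completes
Mihalik's theorem in derived length two, with no assumption on the Dehn function:

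\begin{theorem}\label{main3}
A finitely presented metabelian group is sci, unless it is commensurable with $B(1,m)$
for some $m\geq 1$. Every finitely presented metabelian group is qsf.
\end{theorem}

\noindent
We do not settle the question of Funar and Otera for all solvable groups. We answer it
for metabelian groups and for solvable groups with quasi-polynomial Dehn function. We
also do not know whether the hypothesis on the F{\o}lner function can be removed.
Po\'enaru has announced that all finitely presented groups are qsf (see \cite{Po}).
Nothing below depends on this.

\section{Preliminaries on tameness conditions and F{\o}lner functions}

\noindent
Throughout, $G$ is generated by a finite symmetric set $S$. We write $|g|$ for the word
length, $d(x,y)=|x^{-1}y|$ for the word metric and $B_m=\{g:|g|\leq m\}$. An
{\em $n$-simplex} is an element $\bar x=(x_0,\dots,x_n)$ of $G^{n+1}$. The group $G$
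acts freely on simplices by left translation, preserving diameters, and there are
finitely many orbits of $n$-simplices of diameter at most $D$. A map $f:G\to G$ has
{\em bounded displacement} if $d(x,f(x))$ is bounded. Such a map acts on simplices
coordinatewise.

\subsection{Simple connectivity at infinity}

\begin{definition}
A finitely presented group with Cayley complex $X$ is {\em sci} if for each compact
$K\subset X$ there is a compact $K'\supset K$ such that every loop in $X-K'$ is
null-homotopic in $X-K$.
\end{definition}

\noindent
We do not require one end, so virtually cyclic groups are sci. A function is
{\em quasi-polynomial} if it is at most $\exp((\log x)^k)$ for some $k$ and all large
$x$. Being sci, and having a polynomially bounded or quasi-polynomial Dehn function, are
independent of the presentation and invariant under commensurability.

\subsection{F{\o}lner functions}
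For a finite set $\Phi\subset G$ put
$\partial\Phi=\{(s,x)\in S\times\Phi: sx\notin\Phi\}$. Right translation of $\Phi$
preserves $|\partial\Phi|$, and induction on $|g|$ gives
\begin{equation}\label{shift}
|g\Phi-\Phi|\leq |g|\cdot|\partial\Phi|.
\end{equation}
For amenable $G$ the {\em F{\o}lner function} is the non-decreasing function
\[ \Fol(r)=\min\{|\Phi| : \Phi\neq\emptyset,\ |\partial\Phi|\leq|\Phi|/r\}. \]
Let $\log^*x$ be the number of times one has to apply $\log$ to $x$ to obtain a number
at most $1$.

\begin{definition}
$\Fol$ is of {\em tower type} if there is $c>0$ with $\log^*\Fol(r)\geq c\log r$ for
all large $r$.
\end{definition}

\noindent
A change of $S$ rescales $r$ by at most a constant factor, so this does not depend on
$S$. The next two lemmas are known (see \cite{CS} and \cite{Er}), and we include the
short proofs.

\begin{lemma}\label{growth}
If $r>2m$ then $\Fol(r)>|B_m|/2$.
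\end{lemma}
\begin{proof}
Suppose $|B_m|\geq2|\Phi|$. For each $x\in\Phi$ at least half of the $g\in B_m$ satisfy
$gx\notin\Phi$. Hence $|g\Phi-\Phi|\geq|\Phi|/2$ for some $g\in B_m$, and
$|\partial\Phi|\geq|\Phi|/2m$ by (\ref{shift}).
\end{proof}

\begin{lemma}\label{solv}
The F{\o}lner function of a finitely generated virtually solvable group is not of tower
type.
\end{lemma}
\begin{proof}
Let $A$ be an abelian normal subgroup of an amenable group $G$, and let
$\tau:G/A\to G$ be a set-theoretic section. We measure boundaries in $G/A$ with the
same set $S$. Choose $\Psi\subset G/A$ with $|\partial\Psi|\leq|\Psi|/2r$ and
$|\Psi|=\Fol_{G/A}(2r)$. List the elements $\tau(sx)^{-1}s\tau(x)\in A$, for $s\in S$
and $x\in\Psi$, as $c_1,\dots,c_q$, where $q=|S||\Psi|$.

\vspace{0.1cm}\noindent
Let $U_j$ be the set of products $\prod c_i^{k_i}$ with all $|k_i|\leq j$, and put
$\eta=1/(2r|S|)$. Since $|U_j|\leq(2j+1)^q$, there is $j=O((q/\eta)^2)$ with
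$|U_{j+1}|\leq(1+\eta)|U_j|$. As $c_iU_j\subset U_{j+1}$, the set
$\Phi=\tau(\Psi)U_j$ satisfies
\[ |\partial\Phi|\leq|\partial\Psi||U_j|+q\eta|U_j|\leq|\Phi|/r. \]
Thus $\Fol_G(r)\leq\exp\big(C(r\Fol_{G/A}(2r))^2\big)$ for a constant $C$ and
$r\geq1$. Apply this along the derived series of a solvable normal subgroup of finite
index. We find that $\Fol_G$ is bounded by a fixed iterate of the exponential.
\end{proof}

\subsection{Combings and fillings}
A {\em combing} of $G$ is a family of maps $c_t:G\to G$, $t=0,1,2,\dots$, such that
$c_0(g)=1$, $c_t(g)=g$ for large $t$, and for some constant $K$
\[ d(c_t(g),c_{t+1}(g))\leq1,\qquad d(c_t(x),c_t(y))\leq K\,d(x,y). \]
It has {\em polynomial length} if there is a polynomial $p$ with $c_t(g)=g$ for
$t\geq p(|g|)$. Automatic groups have combings of linear length \cite{ECH}, and
combable groups are of type $FP_\infty$ \cite{Al}.

\vspace{0.1cm}\noindent
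Suppose instead that $G$ is of type $F_n$, and let $E$ be the universal covering of a
$K(G,1)$ with finite $n$-skeleton. Its {\em homological filling functions up to
dimension $n$ are polynomially bounded} if there is a polynomial $p$ such that, for
$2\leq k\leq n$, every integral cellular $(k-1)$-cycle of $\ell^1$-norm $\ell$ in $E$
bounds a chain of norm at most $p(\ell)$.

\vspace{0.1cm}\noindent
Let $C_k=\Z[G^{k+1}]$ be the standard resolution of $\Z$. For maps $f,f':G\to G$ the
prism operator
\[ P_{f,f'}(y_0,\dots,y_k)=\sum_{i=0}^k(-1)^i(fy_0,\dots,fy_i,f'y_i,\dots,f'y_k) \]
satisfies $\partial P_{f,f'}+P_{f,f'}\partial=f'_*-f_*$. We use the two hypotheses of
Theorem \ref{main2} only through the following lemma, whose first case is close to a
construction of Meyer \cite{Me}.

\begin{lemma}\label{fill}
Assume that $G$ has a combing of polynomial length, or that it is of type $F_n$ with
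polynomially bounded homological filling functions up to dimension $n$. Then there are
an equivariant augmentation-preserving chain map $\psi:C_*\to C_*$, a polynomial $p$ and
a number $\rho$ with the following property. For every $n$-simplex $\bar x$ of diameter
at most $D$, the chain $\psi(\bar x)$ is a signed sum of at most $p(D)$ simplices of
diameter at most $\rho$.
\end{lemma}
\begin{proof}
Suppose that we have a combing. We construct $\psi$ degree by degree, starting with the
identity in degree $0$. We require in each degree $k$ the stated bounds, with $p$ and
$\rho_k$ depending on $k$. We also require that all vertices of $\psi(\bar x)$ lie
within $p(D)$ of $x_0$.

\vspace{0.1cm}\noindent
It suffices to treat $\bar x=(1,x_1,\dots,x_k)$. The chain $z=\psi(\partial\bar x)$ is a
reduced cycle. Its number of terms and the lengths of its vertices are polynomially
bounded in $D$. So there is a polynomially bounded $T$ such that $c_T$ fixes all
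vertices of $z$. Set
\[ \psi(\bar x)=1*(c_0)_*z+\sum_{t<T}P_{c_t,c_{t+1}}z, \]
where $1*{}$ prefixes the vertex $1$ to each simplex. This chain has boundary $z$ and
polynomially many terms. These have diameter at most $K\rho_{k-1}+1$ and vertices in
$B_T$.

\vspace{0.1cm}\noindent
In the second case define an equivariant chain map $\alpha:C_*\to C_*(E)$ as follows.
Use the orbit of a vertex in degree $0$, shortest edge paths in degree $1$, fillings of
least norm in degrees $2,\dots,n$, and arbitrary fillings above. In degree $n$ the norm
of $\alpha(\bar x)$ is polynomially bounded in $D$. Take $\psi=\beta\alpha$, where
$\beta:C_*(E)\to C_*$ is any equivariant augmentation-preserving chain map. The bounds
follow because $E$ has finitely many orbits of $n$-cells.
\end{proof}

\section{General position in amenable groups}

\subsection{Sparse sets of simplices}
In this section $\varphi$ denotes a non-decreasing function.

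\begin{definition}
A set $\BB\subset G^{n+1}$ is {\em $\varphi$-sparse} if each $G$-orbit of simplices of
diameter at most $D$ contains at most $\varphi(D)$ elements of $\BB$.
\end{definition}

\noindent
Such a set contains only finitely many simplices of any bounded diameter.

\begin{definition}
The group $G$ {\em outgrows} $\varphi$ if $G$ is amenable, its F{\o}lner function is not
of tower type, and one of the following holds:
\begin{enumerate}
\item[(a)] $\varphi$ is polynomially bounded and $G$ is not virtually nilpotent;
\item[(b)] $\varphi$ is quasi-polynomial and $G$ has exponential growth.
\end{enumerate}
\end{definition}

\begin{proposition}\label{gp}
Suppose that $G$ outgrows $\varphi$, and let $\BB\subset G^{n+1}$ be $\varphi$-sparse.
For every $\rho$ there is a map $f:G\to G$ of bounded displacement such that
$f(\bar x)\notin\BB$ for all $n$-simplices $\bar x$ of diameter at most $\rho$.
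\end{proposition}

\subsection{Three lemmas on F{\o}lner sets}
The first lemma provides F{\o}lner sets of logarithmic diameter. Its proof is the ball
growing argument familiar from graph partitioning (see \cite{LR}).

\begin{lemma}\label{diam}
Let $G$ be amenable and $r\geq1$. There is a non-empty set $\Phi\subset B_R$ with
$|\partial\Phi|\leq|\Phi|/r$, where $R=8|S|\,r\log\Fol(2r)$.
\end{lemma}
\begin{proof}
Take $\Phi_0$ with $|\Phi_0|=\Fol(2r)$ and $|\partial\Phi_0|\leq|\Phi_0|/2r$, and put
$\eta=1/(4|S|r)$. We cut $\Phi_0$ into pieces, one at a time. Let $\Psi$ be the part not
yet used, pick $z\in\Psi$ and set $\Psi_j=\Psi\cap B_jz$. The next piece is $\Psi_j$,
for the least $j$ with $|\Psi_{j+1}|\leq(1+\eta)|\Psi_j|$. Then
$(1+\eta)^j\leq|\Phi_0|$, so $j\leq R$. There are at most $|S|\eta|\Psi_j|$ pairs
$(s,x)$ with $x\in\Psi_j$ and $sx\in\Psi-\Psi_j$.

\vspace{0.1cm}\noindent
A pair joining two different pieces is either of this form or the reverse
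$(s^{-1},sx)$ of one. So the boundaries of all pieces have total size at most
$|\partial\Phi_0|+2|S|\eta|\Phi_0|\leq|\Phi_0|/r$. Hence some piece $\Psi_j$ satisfies
$|\partial\Psi_j|\leq|\Psi_j|/r$, and we take $\Phi=\Psi_jz^{-1}$.
\end{proof}

\noindent
The second lemma is the main point. Once the shape of a random simplex with vertices in
$\Phi$ is known, its position still ranges over a F{\o}lner set, and so over a large
set.

\begin{lemma}\label{spread}
Let $\Phi\subset B_R$ be non-empty with $|\partial\Phi|\leq|\Phi|/r$, and let
$\BB\subset G^j$ be $\varphi$-sparse. Then for every $u>0$
\[ \frac{|\BB\cap\Phi^j|}{|\Phi|^j}\leq\frac{ju}{r}+\frac{\varphi(2R)}{\Fol(u)}. \]
\end{lemma}
\begin{proof}
The number of pairs $(s,\bar z)\in S\times\Phi^j$ with $s\bar z\notin\Phi^j$ is at most
$j|\Phi|^j/r$. Identify each orbit meeting $\Phi^j$ with $G$ by a map
$g\mapsto g\bar z$, and let $\Psi\subset G$ correspond to its intersection with
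$\Phi^j$. Summing over orbits, we obtain $\sum|\partial\Psi|\leq j|\Phi|^j/r$.

\vspace{0.1cm}\noindent
If $|\Psi|<\Fol(u)$ then $|\Psi|<u|\partial\Psi|$. These orbits therefore contain at
most $ju|\Phi|^j/r$ points of $\Phi^j$ in total. Every other orbit contains at least
$\Fol(u)$ points of $\Phi^j$. At most $\varphi(2R)$ of them lie in $\BB$, since they
have diameter at most $2R$.
\end{proof}

\noindent
The third lemma finds a scale at which the last term is small.

\begin{lemma}\label{scale}
If $G$ outgrows $\varphi$ then for every $C\geq2$ there are arbitrarily large $u$ with
\[ C\,\varphi\big(Cu\log\Fol(Cu)\big)\leq\Fol(u). \]
\end{lemma}
\begin{proof}
Put $v=\log\Fol$. It tends to infinity by Lemma \ref{growth}. Suppose that
$\Fol(u)<C\varphi(Cu\,v(Cu))$ for all large $u$. We claim that for some $\theta>0$ and
all large $u$
\begin{equation}\label{jump}
v(Cu)\geq\exp\big(v(u)^\theta\big).
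\end{equation}

\noindent
In case (a) let $\varphi(x)\leq x^k$ for large $x$, with $k\geq1$. By Gromov's theorem,
in the form given in \cite{DW}, a group satisfying $|B_m|\leq m^d$ for a fixed $d$ and
infinitely many $m$ is virtually nilpotent. So Lemma \ref{growth} gives
$\Fol(u)\geq C^2(Cu)^{2k}$ for all large $u$. Then $v(Cu)^k\geq\Fol(u)^{1/2}$, that is,
$v(Cu)\geq\exp(v(u)/2k)$.

\vspace{0.1cm}\noindent
In case (b) let $\varphi(x)\leq\exp((\log x)^k)$ for large $x$, with $k\geq1$. By Lemma
\ref{growth} the function $v$ grows at least linearly, so $Cu\,v(Cu)\leq v(Cu)^3$ for
large $u$. Hence $v(u)\leq\log C+(3\log v(Cu))^k$. In both cases (\ref{jump}) holds with
$\theta=1/(k+1)$.

\vspace{0.1cm}\noindent
Applying (\ref{jump}) twice, we get
$v(C^2u)\geq\exp\exp(\theta v(u)^\theta)\geq\exp v(u)$ for all $u$ beyond some $u_0$.
Thus $\log^*v(C^{2i}u_0)\geq i$ for all $i$. Since $v$ is non-decreasing, $\Fol$ is of
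tower type, which is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{gp}}
We use the local lemma of Erd\H{o}s and Lov\'asz \cite{EL} in the following form.
Consider finitely many events, each of probability at most $1/4\Delta$ and each mutually
independent of all but at most $\Delta$ of the others. Then with positive probability
none of them occurs.

\vspace{0.1cm}\noindent
Put
\[ \Delta=(n+1)^2|B_\rho|^n,\quad \varepsilon=1/4\Delta,\quad
C_0=4(n+1)/\varepsilon,\quad C=16|S|C_0. \]
Choose $u\geq\max(\rho,1)$ as in Lemma \ref{scale}, let $r=C_0u$, and take $\Phi$ and
$R$ from Lemma \ref{diam}. Then $2R\leq Cu\log\Fol(Cu)$, and hence
\begin{equation}\label{small}
\frac{\varphi(2R)}{\Fol(u)}\leq\frac1C\leq\frac\varepsilon2,\qquad
\frac{(n+1)(\rho+u)}{r}\leq\frac\varepsilon2 .
\end{equation}
Let $(m_x)_{x\in G}$ be independent uniformly distributed elements of $\Phi$, and set
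$f(x)=xm_x$. This map has displacement at most $R$. For each $n$-simplex $\bar x$ of
diameter at most $\rho$ let $E_{\bar x}$ be the event that $f(\bar x)\in\BB$.

\vspace{0.1cm}\noindent
Only finitely many of these events are non-empty, because $\BB$ has finitely many
simplices of diameter at most $\rho+2R$. The event $E_{\bar x}$ depends only on the
variables $m_{x_i}$, and $\bar x$ shares a vertex with at most $\Delta$ simplices of
diameter at most $\rho$. It remains to show that $E_{\bar x}$ has probability at most
$\varepsilon$.

\vspace{0.1cm}\noindent
Let $x_0a_1,\dots,x_0a_j$ be the distinct vertices of $\bar x$, so that $j\leq n+1$ and
$|a_i|\leq\rho$. Let $\iota:G^j\to G^{n+1}$ be the equivariant map which repeats
coordinates in the same pattern as $\bar x$. Then $f(\bar x)=x_0\,\iota(\bar z)$, where
the $z_i=a_im_{x_0a_i}$ are independent and $z_i$ is uniform in $a_i\Phi$. By
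(\ref{shift}), the law of $\bar z$ is within total variation distance $j\rho/r$ of the
uniform law on $\Phi^j$. The set $\{\bar z\in G^j: x_0\,\iota(\bar z)\in\BB\}$ is
$\varphi$-sparse. By Lemma \ref{spread} and (\ref{small}), the probability of
$E_{\bar x}$ is at most
\[ \frac{j\rho}r+\frac{ju}r+\frac{\varphi(2R)}{\Fol(u)}\leq\varepsilon. \]
The local lemma now provides the required map $f$. \qed

\section{Proof of Theorem \ref{main1}}

\begin{proposition}\label{sci}
A finitely presented group which outgrows its Dehn function is sci.
\end{proposition}
\begin{proof}
Let $X$ be the Cayley complex, that is, the universal covering of the presentation
complex. Let $\delta$ be the Dehn function, and let $\rho\geq1$ bound the lengths of the
relators. Fix a compact set $K\subset X$.

\vspace{0.1cm}\noindent
Let $Y$ be the union of the closed cells disjoint from $K$, and let $X'$ be the union of
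$Y$ and the 1-skeleton of $X$. Thus $X'$ is obtained from $X$ by deleting a finite
number $\kappa$ of open 2-cells. It is also obtained from $Y$ by adding vertices and
edges, so each component of $Y$ is $\pi_1$-injective in $X'$. It therefore suffices to
show that all edge loops avoiding some finite set of edges are null-homotopic in $X'$.

\vspace{0.1cm}\noindent
Choose a maximal tree in $X'$. It assigns to every edge path $\gamma$ an element
$h(\gamma)\in\pi_1(X')$. This assignment is multiplicative, and a loop $\gamma$ is
null-homotopic in $X'$ if and only if $h(\gamma)=1$. Let $w$ be a word of area $a$
representing the identity. Since $G$ acts freely on the 2-cells of $X$, all but at most
$\kappa a$ translates of a minimal van Kampen diagram for $w$ lie in $X'$. Hence:
\begin{equation}\label{count}
\text{at most $\kappa a$ of the loops labelled $w$ satisfy $h\neq1$.}
\end{equation}

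\noindent
Choose a geodesic word $w_g$ for each $g\in G$. Write $h(x,y)$ for the value of $h$ on
the path from $x$ to $y$ labelled $w_{x^{-1}y}$, and put
\[ \BB=\{(x,y,z)\in G^3: h(x,y)h(y,z)\neq h(x,z)\}. \]
By (\ref{count}) this set is $\varphi$-sparse for $\varphi(D)=\kappa\,\delta(3D)$, and
$G$ outgrows $\varphi$. Let $f$ be given by Proposition \ref{gp}, and set
$h'(x,y)=h(f(x),f(y))$. Then $h'(x,x)=1$, and
\[ h'(x,y)h'(y,z)=h'(x,z) \]
whenever $(x,y,z)$ has diameter at most $\rho$. Consequently the product of the values
of $h'$ is trivial along each backtrack and along the boundary of each 2-cell of $X$,
including the deleted ones. As $X$ is simply connected, this product is trivial along
every edge loop.

\vspace{0.1cm}\noindent
Consider an oriented edge $e$ from $x$ to $y$. By (\ref{count}) we have $h(e)=h(x,y)$
for all but finitely many $e$. The simplices $(x,y,f(y))$ and $(x,f(x),f(y))$ have
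bounded diameter, so they lie outside $\BB$ for all but finitely many $e$. For the
edges which are not exceptional we obtain
\[ h(e)=h(x,f(x))\;h'(x,y)\;h(y,f(y))^{-1}. \]
If a loop $\gamma$ consists of such edges, then $h(\gamma)$ is conjugate to the product
of the values of $h'$ along $\gamma$. Thus $h(\gamma)=1$.
\end{proof}

\vspace{0.1cm}\noindent
{\em End of the proof of Theorem \ref{main1}.}
If $G$ is not virtually nilpotent then it outgrows its Dehn function, and Proposition
\ref{sci} applies. Otherwise a subgroup of finite index is the fundamental group of a
compact nilmanifold covered by $\R^k$. This space is simply connected at infinity unless
$k=2$, in which case the subgroup is $\Z^2$. \qed

\begin{corollary}\label{quasi}
A finitely presented solvable group with quasi-polynomial Dehn function is sci, unless
it is virtually $\Z^2$.
\end{corollary}
\begin{proof}
The virtually nilpotent case was treated above. In the remaining case the group has
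exponential growth, by the theorem of Milnor and Wolf \cite{Mil,Wo}. By Lemma \ref{solv}
it then outgrows its Dehn function.
\end{proof}

\section{Proof of Theorem \ref{main2} and applications}

\subsection{The vanishing theorem}
We use the description of $H^*(G,\Z G)$ as coarse cohomology (compare \cite{Roe}). Call
a function $\omega:G^{k+1}\to\Z$ {\em admissible} if, for every $D$, it is non-zero on
only finitely many simplices of diameter at most $D$. Equivalently, it has finite
support on every orbit. The map sending $\omega$ to
$\bar x\mapsto\sum_g\omega(g^{-1}\bar x)g$ identifies the complex of admissible
functions with ${\rm Hom}_G(C_*,\Z G)$. So this complex computes $H^*(G,\Z G)$.

\vspace{0.1cm}\noindent
Two kinds of maps induce the identity on its cohomology. The first are the equivariant
augmentation-preserving chain maps $\psi$, by the comparison theorem for resolutions.
The second are the maps $f$ of bounded displacement, because composition with $f_*$ and
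with the prism operator $P_{{\rm id},f}$ preserves admissibility.

\vspace{0.1cm}\noindent
Now let $\omega$ be an admissible $n$-cocycle, and take $\psi$, $p$ and $\rho$ from
Lemma \ref{fill}. Let $\kappa$ be the number of $n$-simplices of diameter at most $\rho$
on which $\omega$ is non-zero. If $\bar x$ has diameter at most $D$, then $\psi(\bar x)$
has at most $p(D)$ terms, and each of them has at most $\kappa$ translates in the
support of $\omega$. Since $\psi$ is equivariant, the support of $\psi^*\omega$ is
therefore $\kappa p$-sparse.

\vspace{0.1cm}\noindent
By hypothesis $G$ outgrows every polynomial. Proposition \ref{gp} gives a map $f$ of
bounded displacement such that $f^*\psi^*\omega$ vanishes on all $n$-simplices of
diameter at most $\rho$. In degree $n$ the image of $\psi$ is spanned by such simplices,
so
\[ \psi^*f^*\psi^*\omega=0. \]
The left hand side is cohomologous to $\omega$. This proves Theorem \ref{main2}. \qed

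\subsection{Automatic groups}
We need the following result of Kropholler \cite{Kr}, in the form given in \cite{KMN}.
An elementary amenable group of type $FP_\infty$ is virtually solvable and has finite
virtual cohomological dimension.

\begin{corollary}\label{nilp}
Suppose that $G$ has a combing of polynomial length, or that it is of type $F_\infty$
and each of its homological filling functions is polynomially bounded. Then $G$ is
virtually nilpotent in each of the following cases:
\begin{enumerate}
\item $G$ is amenable, of finite virtual cohomological dimension, and its F{\o}lner
function is not of tower type;
\item $G$ is elementary amenable.
\end{enumerate}
\end{corollary}
\begin{proof}
The group $G$ is of type $FP_\infty$. So (2) is a special case of (1), by the result
just quoted and Lemma \ref{solv}. In case (1) let $G_1$ be a subgroup of finite index
and of finite cohomological dimension $n$. It is of type $FP$, so
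$H^n(G_1,\Z G_1)\neq0$ by \cite[VIII.6.7]{Br}. This group is isomorphic to
$H^n(G,\Z G)$ by Shapiro's lemma. Theorem \ref{main2} shows that $G$ is virtually
nilpotent.
\end{proof}

\vspace{0.1cm}\noindent
{\em Proof of Corollary \ref{auto}.}
An automatic group has a combing of linear length, so the groups in question are
virtually nilpotent by Corollary \ref{nilp}. Subgroups of finite index in automatic
groups are automatic, and nilpotent automatic groups are virtually abelian
\cite[Theorems 4.1.4 and 8.2.8]{ECH}. \qed

\begin{remark}
The ordinary Dehn function would not suffice here. There are polycyclic and metabelian
groups of exponential growth whose Dehn function is quadratic (see \cite{CT}). Corollary
\ref{nilp} says that, when such a group is of type $F_\infty$, one of its higher filling
functions is not polynomially bounded.
\end{remark}

\section{Proof of Theorem \ref{main3}}

\noindent
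The missing ingredient is the following estimate.

\begin{proposition}\label{dehn}
A finitely presented metabelian group with torsion derived subgroup has Dehn function at
most $\exp(O((\log\ell)^2))$.
\end{proposition}

\noindent
Polynomial bounds are known for particular groups of this kind \cite{CT,KR}, and bounds
of exponential type for metabelian groups in general \cite{Wa}. We follow the induction
by which Bieri and Strebel \cite{BS} obtain finite presentations. The difference is that
we use high powers of their relations, so that each step shortens distances by a
definite factor.

\subsection{Preliminaries from Bieri and Strebel}
After passing to a subgroup of finite index, we have an abelian torsion normal subgroup
$A$ of $G$ with $Q=G/A=\Z^n$. We may assume that $n\geq1$, since otherwise $G$ is
finite. The $\Z Q$-module $A$ is finitely generated, so it has finite exponent $e$. We
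regard $Q$ as a lattice in the Euclidean space $\R^n$.

\vspace{0.1cm}\noindent
Since $G$ is finitely presented, \cite[Theorem A and Proposition 2.1]{BS} gives the
following. For every unit vector $v$ there is $\lambda\in\Z Q$ acting as the identity on
$A$, such that $\langle v,\cdot\rangle$ is either strictly positive or strictly negative
on the support of $\lambda$. By compactness of the sphere, finitely many $\lambda$
suffice. So there are $\eta>0$ and an integer $K\geq1$ such that we can always choose
$\lambda$ with
\begin{equation}\label{tame}
\|q\|\leq K\quad\text{and}\quad\pm\langle v,q\rangle\geq\eta
\qquad\text{for all } q\in{\rm supp}\,\lambda,
\end{equation}
where the sign does not depend on $q$.

\vspace{0.1cm}\noindent
We generate $G$ by lifts $t_1,\dots,t_n$ of the basis of $Q$ and by a finite set $\AA$
of module generators of $A$. We choose $\AA$ so that for any two letters
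$s,s'\in\{t_i^{\pm1}\}$ there is $c\in\AA$ with $ss'=cs's$. Fix a finite presentation on
these generators. The {\em cost} of replacing a word by another is the number of
relators used.

\vspace{0.1cm}\noindent
A {\em path} is a word $\gamma$ in the $t_i^{\pm1}$, and $\bar\gamma$ is its image in
$Q$. It is {\em monotone} if it does not contain both $t_i$ and $t_i^{-1}$, for any $i$.
For $b\in\AA$ we call the word ${}^\gamma b=\gamma b\gamma^{-1}$ a {\em conjugate}. Put
\[ M(D)=1+\max\{{\rm Area}\,[a,{}^\gamma b] : a,b\in\AA,\ \gamma\text{ monotone},\
\|\bar\gamma\|\leq D\}. \]
Below, $P$ denotes a polynomial which depends only on the presentation and may change
from line to line.

\subsection{Relations between conjugates}

\begin{lemma}\label{local}
There is a constant $C\geq1$ with the following property. Let $w$ be a product of $N$
factors $({}^\gamma b)^{\pm1}$, where the paths $\gamma$ have length at most $L\geq1$. If
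$w=1$ in $G$, then ${\rm Area}(w)\leq P(N+L)\,M(CL)$.
\end{lemma}
\begin{proof}
(1). We first show that ${}^\gamma b$ can be changed to ${}^{\gamma'}b$ at cost
$O(L^2M(L))$, when $\gamma,\gamma'$ have length at most $L$ and $\bar\gamma=\bar\gamma'$.
Suppose that $\gamma=\gamma_1ss'\gamma_2$, where $ss'\gamma_2$ is monotone. Replace
$ss'$ by $cs's$, move $c$ across ${}^{s's\gamma_2}b$ and cancel it against $c^{-1}$. This
transposes $s$ and $s'$ at cost $O(M(L))$.

\vspace{0.1cm}\noindent
Now read $\gamma$ from right to left. Whenever a letter $s$ precedes a monotone terminal
segment containing $s^{-1}$, bring $s^{-1}$ to the front of that segment and cancel it.
After at most $L^2$ transpositions the path is monotone. Two monotone paths with the
same image differ by a permutation of their letters, and the claim follows.

\vspace{0.1cm}\noindent
(2). Conjugating by $\gamma^{-1}$ and using (1), we see that two conjugates
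${}^\gamma a$ and ${}^{\gamma'}b$ with paths of length at most $L$ commute at cost
$O(L^2M(2L))$. Let $\Lambda=(\Z/e)[Q]$, and let $F$ be the free $\Lambda$-module with
basis $\AA$. A product of conjugates defines an element of $F$, in which
$({}^\gamma b)^{\pm1}$ contributes $\pm\bar\gamma b$. Consider two products with at most
$N$ factors and paths of length at most $L$ which define the same element of $F$. By
normalizing the paths, sorting the factors and using $b^e=1$, we can change one into the
other at cost $P(N+L)M(2L)$.

\vspace{0.1cm}\noindent
(3). Let $J$ be the kernel of $F\to A$. Let $\Lambda_L\subset\Lambda$ and $F_L\subset F$
consist of the elements supported in $[-L,L]^n$, for integers $L\geq0$. The graded ring
$\bigoplus_L\Lambda_L$ is commutative and finitely generated, hence Noetherian, and
$\bigoplus_LF_L$ is a finitely generated module over it. So the graded submodule
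$\bigoplus_L(J\cap F_L)$ is finitely generated. This gives $\xi_1,\dots,\xi_m\in J$ such
that, for every $L$, each element of $J\cap F_L$ has the form $\sum p_i\xi_i$ with
$p_i\in\Lambda_L$.

\vspace{0.1cm}\noindent
In particular, the element defined by $w$ is a sum of $O(L^n)$ terms $q\xi_i$ with
$q\in[-L,L]^n$. Represent each $\xi_i$ by a fixed product of conjugates. Then $q\xi_i$ is
represented by the conjugate of this word by a monotone path. That is a word of bounded
area, freely equal to a product of boundedly many conjugates with paths of length
$nL+O(1)$. By (2) we can change $w$ into the product of these words at cost
$P(N+L)M(CL)$, and the lemma follows.
\end{proof}

\subsection{Shortening commutators}

\begin{lemma}\label{rec}
There is $\kappa<1$ such that $M(D)\leq P(D)\,M(\kappa D)$ for all large $D$.
\end{lemma}
\begin{proof}
Let $\gamma$ be monotone and $x=\bar\gamma$. Since $M$ is non-decreasing, it is enough to
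bound the area of $[a,{}^\gamma b]$ when $D=\|x\|$ is large.

\vspace{0.1cm}\noindent
(1). Permuting the letters of $\gamma$ changes this area by at most
$O(D^2M(D/\sqrt2))$. Indeed, $O(D^2)$ transpositions suffice. At bounded cost, a
transposition turns the commutator into $[a,{}^{\gamma_1c\gamma_2}b]$, where $c\in\AA$
and $\gamma_1\gamma_2$ is the new monotone path. We have
$\langle\bar\gamma_1,\bar\gamma_2\rangle\geq0$, so one of these two vectors has norm at
most $D/\sqrt2$. If it is $\bar\gamma_2$, we remove $c$ by commuting it with
${}^{\gamma_2}b$. If it is $\bar\gamma_1$, we pass to the conjugate word
$[{}^{c^{-1}\gamma_1^{-1}}a,{}^{\gamma_2}b]$ and remove $c$ by commuting it with
${}^{\gamma_1^{-1}}a$. The cost is $O(M(D/\sqrt2))$ in both cases.

\vspace{0.1cm}\noindent
(2). Choose $\lambda$ as in (\ref{tame}) for $v=x/D$. The word $[a,{}^\gamma b]$ is
conjugate to the inverse of $[b,{}^{\gamma^{-1}}a]$, so we may replace $x$ by $-x$. We
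can thus assume that $\langle x,q\rangle\leq-\eta D$ on the support of $\lambda$. Fix
$\theta>0$ with $\theta\leq\eta/K^2$ and $2CnK\theta\leq1/2$, and let
$j=\lfloor\theta D\rfloor$. For $q$ in the support of $\lambda^j$ we have
$\|q\|\leq Kj$ and, as $D$ is large,
\begin{equation}\label{closer}
\|x+q\|^2\leq D^2-2\eta jD+K^2j^2\leq(1-\eta\theta/2)D^2.
\end{equation}
Since $\lambda^j$ acts as the identity and $A$ has exponent $e$, the element $b$ is equal
to a product of $O(j^n)$ conjugates ${}^{w_q}b$. Here $q$ lies in the support of
$\lambda^j$, and $w_q$ is a monotone path with image $q$. By Lemma \ref{local} this
equality costs at most $P(D)M(D/2)$.

\vspace{0.1cm}\noindent
(3). By (1) we may assume that $\gamma=\gamma_1\gamma_2$, where $\gamma_2$ contains
exactly $\min(|x_i|,Kj)$ letters $t_i^{\pm1}$ for each $i$. Substitute for $b$ the
product found in (2). The paths $\gamma_2w_q$ have length at most $2nKj$. By Lemma
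\ref{local}, at total cost $P(D)M(D/2)$ we can replace each ${}^{\gamma_2w_q}b$ by
${}^{\gamma_q}b$, where $\gamma_q$ is monotone with image $\bar\gamma_2+q$.

\vspace{0.1cm}\noindent
The path $\gamma_1\gamma_q$ is monotone. Indeed, if $t_i^{\pm1}$ occurs in $\gamma_1$,
then the $i$-th coordinate of $\bar\gamma_2$ has the sign of $x_i$ and absolute value
$Kj\geq|q_i|$. The image of $\gamma_1\gamma_q$ is $x+q$. By (\ref{closer}), $a$ commutes
with each of the $O(j^n)$ factors ${}^{\gamma_1\gamma_q}b$ at cost $M(\kappa D)$, where
$\kappa^2=\max(1/2,\,1-\eta\theta/2)$. Adding up the costs proves the lemma.
\end{proof}

\vspace{0.1cm}\noindent
{\em End of the proof of Proposition \ref{dehn}.}
Applying Lemma \ref{rec} $O(\log D)$ times gives $M(D)\leq\exp(O((\log D)^2))$. A word of
length $\ell$ representing the identity is freely equal to a product of at most $\ell$
conjugates and their inverses, followed by a path with image $0$. This path becomes
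freely trivial after at most $\ell^2$ transpositions. Each of them has bounded cost and
produces one more conjugate, since
$\gamma_1ss'\gamma_2=({}^{\gamma_1}c)\,\gamma_1s's\gamma_2$. All paths involved have
length at most $\ell$. By Lemma \ref{local} the word has area at most
$P(\ell)M(C\ell)$. \qed

\subsection{End of the proof of Theorem \ref{main3}}
Let $G$ be finitely presented and metabelian. If its derived subgroup is torsion, then
Proposition \ref{dehn} and Corollary \ref{quasi} show that $G$ is sci or virtually
$\Z^2=B(1,1)$.

\vspace{0.1cm}\noindent
Otherwise Mihalik's theorem \cite{Mi} applies. It says that $G$ is sci, or that a
subgroup of finite index maps onto some $B(1,m)$ with finite kernel. In the second case
$G$ is commensurable with $B(1,m)$, because finitely generated metabelian groups are
residually finite \cite{Ha}. The group $B(1,0)=\Z$ is sci, and for $m<0$ the group
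$B(1,m)$ contains $B(1,m^2)$ with index two. This proves the first assertion.

\vspace{0.1cm}\noindent
Finally, sci groups and one-relator groups are qsf, and the qsf property is invariant
under commensurability (see \cite{BM} and \cite[section 3.3]{FO}). Hence $G$ is qsf in
all cases. \qed

\end{document}
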